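\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\I}{{\mathbb I}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\begin{center}
{\Large\bf Two new even unimodular 72-dimensional lattices of minimum 8.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\sc Abstract.}
{\small
We construct two extremal even unimodular lattices of dimension 72
which are isometric neither to each other nor to Nebe's lattice, the
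only example known so far. Both contain the tensor product over
$\Z[\frac{1+\sqrt5}{2}]$ of the icosahedral root lattice $H_3$ and the
Leech lattice. The proof that their minimum is 8 needs no computer.
A related argument gives an even unimodular lattice of dimension 144
and minimum 12.}

\section{Introduction.}

An even lattice $(L,Q)$ is a free $\Z$-module of finite rank with a
positive definite quadratic form $Q:L\to\Z$. It is \emph{unimodular}
if it is its own dual for the bilinear form $Q(x+y)-Q(x)-Q(y)$. The
\emph{norm} of $x$ is $2Q(x)$, and the \emph{minimum} of $L$ is the
least norm of a non-zero vector. An even unimodular lattice of
dimension $n$ has minimum at most $2\lfloor n/24\rfloor+2$, and is
\emph{extremal} in case of equality (see \cite[Chapter 7]{CS}).
Very few extremal lattices are known when $24$ divides $n$. There are
the Leech lattice, four lattices of dimension 48 (see \cite{fourth}),
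and Nebe's lattice $\Gamma$ of dimension 72 \cite{Nebe}.

Nebe obtained $\Gamma$ as a Hermitian tensor product of the Barnes
lattice and the Leech lattice. This is an instance of Turyn's
construction, studied for lattices by Quebbemann \cite{Queb} and
Griess \cite{Griess}. The proofs of extremality in \cite{Nebe} and
\cite{CN} use computer calculations. Subsequent work produced
uniqueness theorems rather than new examples. Nebe and Parker \cite{NP}
showed that $\Gamma$ is the only extremal lattice obtained by Turyn's
construction from a polarisation of the Leech lattice. By
\cite{aut72} it is also the only one in dimension 72 with an
automorphism whose minimal polynomial has an irreducible factor of
degree greater than 36. Sakamoto \cite{Sak} recently used Hermitian
tensor products to reach dimension 88, but to my knowledge it has
remained open whether $\Gamma$ is unique in its dimension.

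We show that there are at least three extremal even unimodular
lattices of dimension 72 (Theorem \ref{main}). As in Turyn's
construction we glue three copies of the Leech lattice, but the glue is
twisted by powers of the golden ratio $\tau$. This replaces the
symmetry between the three copies by the icosahedral group. A vector of
norm 6 then has to project to a minimal vector of the Leech lattice
along each of the fifteen twofold axes of the icosahedron. This
condition is rigid enough to be analysed by hand with Tits' icosian
description of the Leech lattice \cite{Tits}. What is left is a problem
about a 6-dimensional symplectic space over $\F_4$, of which we give
two solutions. The passage from $\Z[\tau]$-lattices to even unimodular
$\Z$-lattices is the one used in \cite{CH} and \cite{golden}.

We do not classify the extremal lattices of dimension 72, nor even
those given by our construction, and the existence of an extremal
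lattice of dimension 96 remains open. The method does give minimum 12
in dimension 144, where the extremal bound is 14 (Section \ref{S144}).

\section{A tensor product construction over $\Z[\tau]$.}

Let $\tau^2=\tau+1$, $R:=\Z[\tau]$ and $K:=\Q(\tau)$. Then
$R/2R=\F_4$, and the totally positive units of $R$ are the $\tau^{2k}$.
The totally positive elements of $R$ of trace at most 4 are $1$,
$\tau^{\pm2}$ and $2$. Define
$$\lambda:K\to\Q,\qquad \lambda(a+m\tau):=a
 =\tr_{K/\Q}\Big(\frac{a+m\tau}{2+\tau}\Big).$$
An \emph{$R$-lattice} $(M,q)$ is a free $R$-module with a totally
positive definite quadratic form $q:M\to R$. We write
$b(x,y):=q(x+y)-q(x)-q(y)$ and $Q:=\lambda\circ q$.
Since $2+\tau$ is a totally positive generator of the different,
$(M,Q)$ is an even unimodular $\Z$-lattice if $b$ is unimodular.
The only totally positive $\gamma\in R$ with $\lambda(\gamma)=1$ are
$1$ and $\tau^2$. So $(M,Q)$ has minimum at least 4 if and only if no
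value of $q$ is a unit.

\subsection{The icosian Leech lattice.}

The icosian ring $\I$ is a maximal order in the quaternion algebra
$(-1,-1)_K$. We use the following standard facts (see \cite{Tits},
\cite[Chapter 8]{CS}). With $q(a)=|a|^2:=a\bar a$ it is a unimodular
$R$-lattice. Its one-sided ideals are principal. There is an
isomorphism $\I/2\I\cong\F_4^{2\times2}$, which we fix, and it takes
$\bar a$ to the adjugate and $|a|^2$ to the determinant. The elements
with $|a|^2=1$ form a group $\I^1\cong\SL_2(5)$ that maps onto
$\SL_2(\F_4)$.

Choose distinct maximal left ideals $X,Y$ containing $2$. They have
index 16, and $X+Y=\I$, $X\cap Y=X\bar X=Y\bar Y=2\I$.
Following Tits put
$$\Lambda:=\{a\in\I^3\mid a_1\equiv a_2\equiv a_3 \bmod X,\
 a_1+a_2+a_3\in Y\},\qquad
 h(a,a'):=\frac12\sum_{i=1}^3a_i\overline{a_i'},$$
and $q(a):=h(a,a)$. The elements of $\Lambda$ are the
$(y+m_1,y+m_2,y+m_3)$ with $y\in Y$, $m_i\in X$ and $\sum m_i\in2\I$.
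Hence $h$ takes values in $\I$. As $[\I^3:\Lambda]=16^3$, the
$R$-lattice $\Lambda$ is unimodular of rank 12. A non-zero
$a\in\Lambda$ has three non-zero coordinates, or exactly two which lie
in $X$, or exactly one which lies in $2\I$. In each case the integer
$Q(a)$ is at least 2. So $(\Lambda,Q)$ is the Leech lattice, and no
value of $q$ on $\Lambda$ is a unit.

Let $e_{ij}$ be the matrix units and
$V:=e_{11}(\Lambda/2\Lambda)\cong\F_4^6$. The rule
$h(v,w)=\la v,w\ra e_{12}$ defines a non-degenerate alternating form on
$V$. We identify $\Lambda/2\Lambda$ with $V\times V=\F_4^2\otimes V$
by $a\mapsto(e_{11}a,e_{12}a)$. If $a,a'$ have classes $(v,v')$ and
$(w,w')$, then
\begin{equation}\label{dict}
h(a,a')\equiv
\begin{pmatrix}\la v,w'\ra&\la v,w\ra\\ \la v',w'\ra&\la v',w\ra\end{pmatrix},
\qquad q(a)\equiv\la v,v'\ra\pmod 2 .
\end{equation}
We call the span of $v$ and $v'$ the \emph{support} of $a$. The
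$\I$-submodules of $\Lambda/2\Lambda$ are the $U\times U$ for subspaces
$U\le V$. Subspaces of dimension 1 and 2 are called \emph{points} and
\emph{lines}.

A vector $r\in\Lambda$ with $q(r)=2$ will be called a \emph{root}.

\begin{lemma}\label{roots}
Let $r,r'$ be roots and $d:=4-|h(r,r')|^2$.
\begin{itemize}
\item[(a)] $\I r$ is primitive in $\Lambda$. The support of $r$ is a
totally isotropic line $\ell(r)$, called a \emph{root line}.
\item[(b)] $d$ is totally non-negative and not a unit. It is zero if
and only if $r'\in\I r$.
\item[(c)] If $d=2$, then $\ell(r)\cap\ell(r')=0$, and
$(\ell(r)+\ell(r'))^\perp=\ell(r'')$ for a root $r''$ with
$h(r,r'')=h(r',r'')=0$.
\item[(d)] If the pairing between $\ell(r)$ and $\ell(r')$ is
degenerate, then $|h(r,r')|^2\in\{0,2,4\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because 2 is prime in $R$ and $q$ takes no unit value.
The Cauchy--Schwarz inequality and (a) give the first and last
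statements of (b). Suppose $d\ne0$, and write the orthogonal complement
of $S:=\I r+\I r'$ as $\I r''$. Up to units, the $R$-lattices $S$ and
$\I r''$ have determinants $d^4$ and $q(r'')^4$. Since $\Lambda$ is
unimodular, $q(r'')$ divides $d$, and the quotient is a unit exactly
when $S$ is primitive. Now $q(r'')$ is not a unit, so neither is $d$.
If $d=2$, then $S$ is primitive and some $\tau^kr''$ is a root, which
gives (c). In (d) we have $|h(r,r')|^2=2\gamma$ with $\gamma\in R$ by
\eqref{dict}. Both $\gamma$ and $2-\gamma$ are totally non-negative, so
$\gamma\in\{0,1,2\}$.
\end{proof}

\subsection{The lattices $L(N)$.}

Give $K^3$ the inner product $(s,s'):=\frac12\sum s_is_i'$. The root
system $\Phi$ of type $H_3$ consists of the 30 cyclic permutations of
$$(\pm2,0,0)\quad\mbox{and}\quad(\pm\tau,\pm1,\pm\tau^{-1}).$$
Its reflection group $W\cong C_2\times A_5$ is transitive on $\Phi$.
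The $R$-span $H$ of $\Phi$ is the preimage in $R^3$ of the code
$\F_4(\tau,1,\tau^2)$. It has determinant 2 and dual lattice
$$H^\#=\{s\in R^3\mid \tau s_1+s_2+\tau^2s_3\in 2R\}=H+R(1,1,1).$$

\begin{definition}
An $R$-lattice $N$ with $2\Lambda\subset N\subset\Lambda$ is
\emph{Lagrangian} if $N/2\Lambda$ has dimension $6$ over $\F_4$ and
$q(N)\subset2R$. For such $N$ put
$$L(N):=\{(x_1,x_2,x_3)\in\Lambda^3\mid
 \tau x_1+x_2+\tau^2x_3\in2\Lambda,\ \ x_1+x_2+x_3\in N\}$$
with the quadratic form $q(x):=\frac12(q(x_1)+q(x_2)+q(x_3))$.
\end{definition}

The first congruence defines $H^\#\otimes_R\Lambda$, the dual of
$H\otimes_R\Lambda$. The map $x\mapsto x_1+x_2+x_3$ identifies the
quotient of these two lattices with $\Lambda/2\Lambda$, and
$q(n,n,n)=\frac32q(n)$. So $L(N)$ is a unimodular $R$-lattice, and
$(L(N),Q)$ is an even unimodular lattice of dimension 72. The
reflections in $W$ act trivially on $H^\#/H$. Therefore
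$W\le\Aut(L(N))$, where $\Aut$ always refers to the $\Z$-lattice.

In Section \ref{Two} we define two Lagrangian sublattices $N_1$ and
$N_2$. Put $L_i:=(L(N_i),Q)$.

\begin{theorem}\label{main}
The lattices $L_1$ and $L_2$ are extremal even unimodular lattices of
dimension $72$, and $L_1$, $L_2$, $\Gamma$ are pairwise non-isometric.
The group $\Aut(L_1)$ contains $A_5\times C_{10}$. The group
$\Aut(L_2)$ contains $A_5\times C_2$, and its order is not divisible
by $25$.
\end{theorem}

Extremality is proved in Sections \ref{Six} and \ref{Two}, and the
three lattices are distinguished in Section \ref{Iso}.

\section{The vectors of norm 6 in $L(N)$.}\label{Six}

\begin{lemma}\label{rigid}
Let $f:K^3\to K$ be a quadratic form such that $\lambda\circ f$ is
constant on $\Phi$. Then $f$ is a multiple of $s\mapsto(s,s)$.
\end{lemma}

\begin{proof}
Write $f=\sum f_is_i^2+\sum_{i<j}c_{ij}s_is_j$ and let $4a$ be the
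constant. Varying the signs in $(\tau,\pm1,\pm\tau^{-1})$ gives
$\lambda(\tau c_{12})=\lambda(c_{13})=\lambda(\tau^{-1}c_{23})=0$.
Together with the cyclic permutations this yields
$\lambda(c_{ij})=\lambda(\tau c_{ij})=0$, so $c_{ij}=0$.
The permutations of $(2,0,0)$ give $f_i=a+m_i\tau$ with $m_i\in\Q$.
Then $4a=\lambda(\tau^2f_1+f_2+\tau^{-2}f_3)=4a+m_1-m_3$. So
$m_1=m_3$, and likewise $m_2=m_1$.
\end{proof}

\begin{theorem}\label{crit}
Let $N$ be Lagrangian and assume that
\begin{itemize}
\item[(A)] $N$ contains no root, and
\item[(B)] whenever the support of an element of $N$ is a point, this
point lies on a root line.
\end{itemize}
Then $(L(N),Q)$ has minimum $8$.
\end{theorem}

\begin{proof}
Suppose that $0\neq x\in L(N)$ has $Q(x)\le3$. For $s\in K^3$ put
$x(s):=\frac12\sum s_ix_i$. Then $x(H)\subset\Lambda$.

\smallskip\noindent
\emph{Step 1: $x(s)\neq0$ for all $s\in\Phi$.}
Otherwise we may assume $x_1=0$, by the action of $W$. Since
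$1+\tau^2$ is invertible modulo 2, the two congruences give
$x_2,x_3\in N$. By (A) the form $\frac12q$ takes no unit value on $N$,
so $Q\ge4$ on $N\setminus\{0\}$. Hence $Q(x)\ge4$ if $x_2$ and $x_3$
are both non-zero. If one of them is zero, the other lies in
$2\Lambda$, and again $Q(x)\ge4$.

\smallskip\noindent
\emph{Step 2: reduction to $q(x(s))=(s,s)$.}
Summing over the 30 elements of $\Phi$ gives
$$\sum_{s\in\Phi}Q(x(s))=20\,Q(x)\le60 .$$
By Step 1 every term is at least 2, so every term equals 2. By Lemma
\ref{rigid} we have $q(x(s))=\frac c2(s,s)$, where $c=q(x_i)=2+m\tau$
with $m\in\Z$. As $q(x)=\frac32c$ lies in $R$, the integer $m$ is even.
As $c$ is totally positive, $c=2$ or $c=2\tau^2$. In the second case
replace $x$ by $\tau^{-1}x$. Now $q(x(s))=(s,s)$ for all $s$, and
$x(s)$ is a root for $s\in\Phi$. We can write
$$h(x(s),x(s'))=(s,s')+\psi(s,s'),$$
where $\psi$ is an alternating $K$-bilinear map from $K^3\times K^3$ to
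the pure quaternions.

\smallskip\noindent
\emph{Step 3: either $x_2,x_3\in\I x_1$, or $\psi=0$.}
Consider the six planes in $K^3$ orthogonal to the cyclic permutations
of $(0,1,\pm\tau)$. Each is spanned by some $s,s'\in\Phi$ with
$(s,s')=\tau$, for example by $(2,0,0)$ and $(\tau,1,-\tau^{-1})$.
The number $d$ of Lemma \ref{roots} for the roots $x(s),x(s')$
satisfies
$$d+|\psi(s,s')|^2=4-\tau^2 .$$
The right hand side has trace 5. If both summands were non-zero, they
would have traces 2 and 3 and so be units, against Lemma
\ref{roots}(b). So either $\psi$ vanishes on the plane, or $x$ maps the
plane into a subspace of quaternionic dimension 1. If the latter
happens for two planes, then $x(K^3)$ lies in such a subspace, because
the planes meet and $s\mapsto x(s)$ is injective. Then
$x_2,x_3\in\I x_1$. Otherwise $\psi$ vanishes on five of the planes.
Their normals span $K^3\cong\bigwedge^2K^3$, so $\psi=0$.

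\smallskip
In both cases we get a contradiction from $n:=x_1+x_2+x_3\in N$.

\smallskip\noindent
\emph{Step 4: the case $x_2=ux_1$, $x_3=u'x_1$.}
Here $1,u,u'\in\I^1$ are pairwise orthogonal, so $u,u'$ generate a
quaternion group of order 8. All such subgroups of $\I^1$ are conjugate
and $\I$ contains the Hurwitz order, so $1+u+u'+uu'\in2\I$. Hence $n$
is congruent modulo $2\Lambda$ to the root $uu'x_1$, against (A).

\smallskip\noindent
\emph{Step 5: the case $\psi=0$.}
The $\I$-span of $x(H)$ is isometric to $\I\otimes_RH$. It has
determinant $2^4$ over $R$, hence index 16 in $\Lambda$. So it is a
maximal $\I$-submodule and corresponds to a hyperplane of $V$.
For $s\in H$ we have $h(n,x(s))=((2,2,2),s)\in2R$. Also
$n\notin2\Lambda$, because $q(n)=6$. By \eqref{dict} the support of $n$
is a point $p$, and the hyperplane is $p^\perp$.

By (B) there is a root $r$ with $p\subset\ell(r)$. By Lemma
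\ref{roots}(d) the quadratic form $f(s):=|h(x(s),r)|^2$ takes only the
values $0,2,4$ on $\Phi$. So $\lambda(\tau f)$ vanishes on $\Phi$, and
$f$ is constant on $\Phi$ by Lemma \ref{rigid}. But $x_1,x_2,x_3$ is an
orthogonal basis for $h$ consisting of roots, so
$\sum_i|h(x_i,r)|^2=2q(r)=4$. The constant would be $\frac43$, a
contradiction.

Thus the minimum is at least 8, which is the extremal bound.
\end{proof}

\section{Two sublattices $N$ for which the minimum is 8.}\label{Two}

We specify $N$ by its image in $V\times V$. By \eqref{dict}, the
Lagrangian sublattices correspond to the 6-dimensional subspaces all of
whose elements $(v,v')$ satisfy $\la v,v'\ra=0$.

\subsection{A sublattice attached to a point.}

The submodules $\Lambda\cap X^3\supset(2\I)^3$ have index $16$ and
$16^3$ in $\Lambda$. They correspond to subspaces $V_5\supset V_3$ of
dimension 5 and 3, and $V_3$ is totally isotropic. Put
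$V_1:=V_5^\perp\subset V_3$. For $\pi\in X\setminus2\I$ we have
$h(a,(2\pi,0,0))=a_1\bar\pi\in2\I$ for all $a\in\Lambda\cap X^3$.
So $V_1$ lies on the line of the root $(2,0,0)$, and likewise on those
of $(0,2,0)$ and $(0,0,2)$.

Write $\bar v$ for the image of $v\in V_5$ in the symplectic space
$V_5/V_1$. Choose a symplectic basis of this space whose first two
vectors span $V_3/V_1$, and in this basis let
$$A:=\begin{pmatrix}A_0&0\\0&A_0^{t}\end{pmatrix},\qquad
 A_0:=\begin{pmatrix}0&1\\1&\tau\end{pmatrix}\in\SL_2(\F_4).$$
Then $A$ preserves $V_3/V_1$, and $\la\bar v,A\bar v\ra=0$ for all $v$.
Its minimal polynomial $t^2+\tau t+1$ is irreducible over $\F_4$.
Define the Lagrangian sublattice $N_1$ by
$$N_1/2\Lambda:=\{(v,v')\in V_5\times V_5\mid \bar v'=A\bar v\}.$$

\begin{prop}\label{P1}
$N_1$ satisfies (A) and (B), and it is preserved by an element of order
$5$ in $\I^1$.
\end{prop}

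\begin{proof}
As $A$ has no eigenvector, the only point that occurs as a support is
$V_1$. This gives (B).

Suppose that $r\in N_1$ is a root, with class $(v,v')$. Then
$\bar v\neq0$, and $\ell(r)$ maps injectively onto the irreducible
$A$-module spanned by $\bar v$ and $A\bar v$. Since $r\in X^3$, the
$|r_i|^2$ lie in $2R$. Their sum is 4, so one coordinate vanishes, say
$r_3=0$. Modulo $(2\I)^3$ the module $\I r$ then lies in
$\{(a,a,0)\mid a\in X/2\I\}$, which has order 16. Hence
$\ell(r)\cap V_3\neq0$. By irreducibility the image of $\ell(r)$ is
$V_3/V_1$, so $r\in(2\I)^3$. Then $r$ has only one non-zero coordinate
and $\ell(r)$ contains $V_1$, against the injectivity. This proves (A).

Finally $(v,v')\mapsto(v',v+\tau v')$ preserves $N_1/2\Lambda$. This
map is the action of $A_0$, which has order 5 and lifts to an element
of order 5 in $\I^1$.
\end{proof}

\subsection{A sublattice attached to a root line.}

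Fix a root $r_0$ and put $\ell:=\ell(r_0)$. Let $\mathcal S$ be the set
of those lines $\ell(r)$ for which $r$ is a root, $h(r,r_0)=0$, and
$\ell(r)\cap\ell$ is a point. Every line in $\mathcal S$ lies in
$\ell^\perp$, and its image in the 2-dimensional symplectic space
$\ell^\perp/\ell$ is a point.

\begin{lemma}\label{gamma}
There is a non-degenerate alternating form $\gamma$ on $\ell^\perp$
that vanishes on $\ell$ but on no line in $\mathcal S$.
\end{lemma}

\begin{proof}
We claim that two distinct lines $\ell(r),\ell(r')\in\mathcal S$ meet
$\ell$ in the same point if and only if they have the same image in
$\ell^\perp/\ell$. By Lemma \ref{roots}, $|h(r,r')|^2$ is 0 or 2.
If it is 2, the lines intersect trivially and are not orthogonal. So
they meet $\ell$ in different points and have different images.

If $h(r,r')=0$, the lines are orthogonal and so have the same image.
Hence they lie in a 3-dimensional space and meet in a point $p$.
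Choose $\beta,\beta'\in\I$ such that $\beta r$ has support $p$ and
$a:=\frac12(\beta r+\beta'r')\in\Lambda$. Choose $\delta\in\I$ such
that $\delta r$ has support $\ell(r)\cap\ell$. As $h(a,r_0)=0$, the
support of $a$ lies in $\ell^\perp$, so
$\delta\bar\beta=h(\delta r,a)\in2\I$. This says that the rank one
matrices $\delta$ and $\beta$ over $\F_4$ have the same row space. So
$\delta r$ and $\beta r$ have the same support, that is,
$p\subset\ell$. This proves the claim.

Hence there is a bijection $f$ from the five points of $\ell$ to the
five points of $\ell^\perp/\ell$ which sends $\ell'\cap\ell$ to the
image of $\ell'$, for all $\ell'\in\mathcal S$. The bijections induced
by linear isomorphisms form a coset of ${\rm PGL}_2(\F_4)=A_5$.
Since $S_5$ contains fixed point free permutations of both parities,
there is a linear isomorphism $g:\ell\to\ell^\perp/\ell$ with
$g(p)\neq f(p)$ for all five points $p$. Any alternating form with
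$\gamma(v,u)=\la gv,u\ra$ for $v\in\ell$, $u\in\ell^\perp$ has the
required properties.
\end{proof}

Fix such a form and define
$$N_2/2\Lambda:=\{(v,v')\in\ell^\perp\times V\mid
 \la v',u\ra=\gamma(v,u)\mbox{ for all }u\in\ell^\perp\}.$$
This space has dimension $4+2$, and $\la v',v\ra=\gamma(v,v)=0$. So
$N_2$ is Lagrangian.

\begin{prop}\label{P2}
$N_2$ satisfies (A) and (B). The classes in $N_2/2\Lambda$ whose
support has dimension at most $1$ are the $(0,v')$ with $v'\in\ell$.
\end{prop}

\begin{proof}
Let $(v,v')\in N_2/2\Lambda$. Since $\gamma$ is non-degenerate and
$\ell$ is its own orthogonal space for $\gamma$, we have
\begin{equation}\label{steps}
v'\in\ell^\perp\iff v\in\ell,\qquad\qquad v'\in\ell\iff v=0 .
\end{equation}
If $v'$ is a multiple of $v$, then \eqref{steps} gives first
$v\in\ell$ and then $v=0$. This proves the second statement, and (B).

Now suppose that $(v,v')$ is the class of a root $r$. Then $v\ne0$, so
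$v'\notin\ell$ and $r\notin\I r_0$. Since $v\in\ell^\perp$, Lemma
\ref{roots} shows that $|h(r,r_0)|^2$ is 0 or 2.

If it is 0, then $v'\in\ell^\perp$ and so $v\in\ell$. Thus
$\ell(r)\in\mathcal S$, and $\gamma(v,v')=\la v',v'\ra=0$ contradicts
the choice of $\gamma$.

If it is 2, then $v'\notin\ell^\perp$ and so $v\notin\ell$. Let $u$
span $\ell\cap v'^\perp$. The line $(\ell+\ell(r))^\perp$ is spanned by
$u$ and $v$, and it belongs to $\mathcal S$ by Lemma \ref{roots}(c).
But $\gamma(v,u)=\la v',u\ra=0$, again a contradiction.
\end{proof}

By Theorem \ref{crit} both $L_1$ and $L_2$ are extremal. The element of
order 5 in Proposition \ref{P1} acts on $L_1$ coordinatewise and
commutes with $W$, so $A_5\times C_{10}\le\Aut(L_1)$.

\section{The three lattices are not isometric.}\label{Iso}

By \cite[Section 6]{aut48} the full automorphism group of $\Gamma$ is
$(\PSL_2(7)\times\SL_2(25)):2$. It has no subgroup $A_5$, because $5$
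does not divide $|\PSL_2(7)|$ and $\SL_2(25)$ has only one involution.
So neither $L_1$ nor $L_2$ is isometric to $\Gamma$. As $25$ divides
$|\Aut(L_1)|$, Proposition \ref{no25} below completes the proof of
Theorem \ref{main}.

We quote three facts about the Leech lattice.
\begin{itemize}
\item[(F1)] Its minimal vectors form a spherical 11-design
\cite{Venkov}.
\item[(F2)] The isometry group of the $R$-lattice $(\Lambda,q)$ is the
central product of $\I^1$ and the group $2.J_2$ of $\I$-linear
isometries. The latter is transitive on the modules $\I r$, where $r$
is a root (\cite{Tits}, \cite{CH}).
\item[(F3)] The fixed lattice of an automorphism of order 5 has
$\Z$-rank $0$, $4$ or $8$ \cite{ATLAS}.
\end{itemize}

\begin{lemma}\label{design}
Let $(M,q)$ be a unimodular $R$-lattice of rank $12$ on which $q$ takes
no unit value, and let $\Sigma:=\{r\in M\mid q(r)=2\}$. Decompose
$M\otimes_\Z\R=U_1\oplus U_2$ according to the two real embeddings of
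$K$, with quadratic forms $q_1,q_2$. Then $\Sigma\neq\emptyset$, and
every polynomial of degree at most $7$ has the same mean on $\Sigma$ as
on the product of spheres $q_1=q_2=2$. A real quadratic form that
vanishes on $\Sigma$ is a multiple of $q_1-q_2$.
\end{lemma}

\begin{proof}
$(M,Q)$ is the Leech lattice. Its minimal vectors have $q=2+m\tau$,
where $m=(q_1-q_2)/\sqrt5$. Total positivity gives $-1\le m\le3$, and
$m=-1,3$ give units. So on the minimal vectors the polynomial
$\chi:=\frac12(m-1)(m-2)$ of degree 4 is the characteristic function of
$\Sigma$. Applying (F1) to $\chi^2$ shows $\Sigma\ne\emptyset$.
Applying it to $\chi f$ shows that for $\deg f\le7$ the sum of $f$ over
$\Sigma$ does not change if $f$ is composed with an element of
$O(U_1)\times O(U_2)$. Averaging over this group gives the statement on
means. Applied to $f^2$, it shows that a quadratic form $f$ vanishing
on $\Sigma$ vanishes on the whole product of spheres. So $f$ is a
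multiple of $q_1-q_2$.
\end{proof}

\begin{prop}\label{no25}
The order of $\Aut(L_2)$ is not divisible by $25$.
\end{prop}

\begin{proof}
Write $L=L_2$ and $N=N_2$. Let $e:=(0,1,\tau)$ and $E:=e^\perp\le K^3$.
The reflections along $\Phi\cap E$ generate a dihedral group
$D=\la z,\sigma\ra$, with $z$ of order 5 and $\sigma$ a reflection. The
$R$-span $P$ of $\Phi\cap E$ has determinant $4-\tau^2$, a prime of
norm 5. So $P=H\cap E=H^\#\cap E$ and $P^\#=(1-z)^{-1}P$. The fixed
lattice of $z$ in $L$ is $e\otimes N$, with
$Q(e\otimes n)=\tr(q(n)/2)$. Its orthogonal complement in $L$ is
$C:=P\otimes\Lambda$.

Suppose that 25 divides $|\Aut(L)|$. Then some element $y\notin\la z\ra$
of 5-power order commutes with $z$.

\smallskip\noindent
\emph{Step 1: we may assume that $y$ centralises $D$.}
The element $t:=\sigma y\sigma y^{-1}$ commutes with $z$ and is trivial
on $e\otimes N$. Since $L$ is unimodular, $t$ is trivial on
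$C^\#/C=(1-z)^{-1}C/C$. So $\mu:=(t-1)/(z-1)$ is an endomorphism of
$C$. Its eigenvalues are algebraic integers, which forces $t^5=1$.
On $C$ the five elements $(z^k-1)/(z-1)$, $0\le k\le4$, differ by units
of $\Z[z]\cong\Z[\zeta_5]$. Hence $C$ is the orthogonal sum of the
kernels of the $t-z^k$. Every minimal vector of $C$ lies in one of
these summands. For $s\in\Phi\cap E$ and $v$ minimal in $\Lambda$ the
vector $s\otimes v$ has norm 8, so it is minimal. The minimal vectors
of $\Lambda$ generate it and do not split into two orthogonal subsets.
So one summand contains $s\otimes\Lambda$. It is $z$-invariant, hence
equal to $C$. Thus $t\in\la z\ra$ and $y$ normalises $D$. After
multiplying $y$ by a power of $z$, it centralises $D$.

\smallskip\noindent
\emph{Step 2: $y$ is $R$-linear.}
As a $\Q$-algebra, ${\rm End}_K(E)$ is generated by $D$. So $y$ acts on
$C$ as $1\otimes y_2$ with an isometry $y_2$ of the $R$-lattice
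$\Lambda$. On $e\otimes N$ it acts by a $\Z$-linear automorphism $y_1$
of $N$ that preserves $\tr q$. Apply Lemma \ref{design} to
$(N,\frac12q)$. The set $\Sigma=\{n\in N\mid q(n)=4\}$ consists of the
minimal vectors for $\tr q$, so it is permuted by $y_1$. Hence $y_1$
multiplies $q_1-q_2$ by a real number, which is 1 because $y_1$ has odd
order. So $y_1$ preserves $q$, and therefore it is $R$-linear.

\smallskip\noindent
\emph{Step 3: $y_1=y_2$ on $K\Lambda$.}
The vector $s=(0,2,0)$ has component $\frac2{2+\tau}e$ along $e$. For
$n\in N$ we get
$$y(s\otimes n)-s\otimes y_2n
 =\tfrac2{2+\tau}\,e\otimes(y_1n-y_2n)\in e\otimes N .$$
So $\delta:=(y_1-y_2)/\sqrt5$ maps $N$ into $\Lambda$. For $n\in\Sigma$
both conjugates of $q(\delta n)$ lie in $[0,\frac{16}5]$. As
$q(\delta n)$ is not a unit, it is $0$, $2$ or $3$. Hence
$(q_1-q_2)\circ\delta$ vanishes on $\Sigma$, and Lemma \ref{design}
gives $q\circ\delta=\kappa q$ with $\kappa\in\{0,\frac12,\frac34\}$.
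The value $\frac34$ is impossible because $b(N,N)=2R$.

Suppose $\kappa=\frac12$. Then $\delta N$ is unimodular, so it equals
$\Lambda$. The map $\alpha:=\delta^{-1}y_2$ satisfies $\alpha\Lambda=N$
and $\alpha\alpha^*=2$, where $*$ denotes the adjoint. Since
$1+\sqrt5\alpha^{-1}=y_2^{-1}y_1$ is an isometry,
$\alpha+\alpha^*=-\sqrt5$. It follows that $\omega:=\alpha+\tau^{-1}$
is an isometry of $\Lambda$ with $\omega^2+\omega+1=0$, and that
$N/2\Lambda$ is one of its eigenspaces. By (F2), $\omega$ acts on
$\F_4^2\otimes V$ as $g_1\otimes g_2$, with symplectic maps $g_i$ of
order dividing 3. One of them is trivial, since $\omega$ has no
eigenvalue 1. So $N/2\Lambda$ is spanned by classes whose support is a
point. This contradicts Proposition \ref{P2}. Hence $\kappa=0$.

\smallskip\noindent
\emph{Step 4.}
Now $y_2\neq1$ is an isometry of $\Lambda$ of 5-power order that
preserves $N$. By (F2) write $y_2=g_1g_2$, with $g_1\in\I^1$ and an
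$\I$-linear $g_2$, both of 5-power order. By Proposition \ref{P2},
$y_2$ preserves $\{0\}\times\ell$. So $g_1$ is triangular modulo 2,
which gives $g_1=1$. Then $g_2$ preserves $\ell$ and $\gamma$. As
$g_2$-modules, $\ell^\perp/\ell$ and $V/\ell^\perp$ are both dual to
$\ell$. Hence the characteristic polynomial of $g_2$ on $V$ is the cube
of that of an element of order 5 in $\SL_2(\F_4)$. Lift this element to
$\zeta\in\I^1$ of order 5. Then $\zeta g_2$ has order 5, and its fixed
space in $\F_4^2\otimes V$ has dimension 6. So its fixed lattice in
$\Lambda$ has $\Z$-rank 12, against (F3).
\end{proof}

\section{An even unimodular 144-dimensional lattice of minimum 12.}\label{S144}

Let $(P,Q)$ be an even unimodular lattice of minimum 6 that is a left
$\I$-module, with $\I^1$ acting by isometries. Then $Q=\lambda\circ q$
for a totally positive definite quaternionic Hermitian form $q$. An
example is Nebe's 48-dimensional lattice $P_{48n}$ \cite{cyclo}, which
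is invariant under a central product of $\SL_2(13)$ and $\I^1$.

Write $X=\I\pi$ and $Y=\I\pi'$ with $|\pi|^2=|\pi'|^2=2$. Then
$\bar\pi P$ and $\bar\pi'P$ form a polarisation of $P$. Turyn's
construction (\cite{Queb}, \cite{Griess}) gives the even unimodular
lattice
$$T(P):=\{x\in P^3\mid x_1\equiv x_2\equiv x_3\bmod\bar\pi P,\
 x_1+x_2+x_3\in\bar\pi'P\}$$
with $Q(x):=\frac12\sum Q(x_i)$. The general estimate in \cite{Griess}
shows that its minimum is 10 or 12. We decide between the two by letting
the roots of $\Lambda$ play the part of $\Phi$.

\begin{theorem}
$T(P)$ has minimum $12$. In particular $T(P_{48n})$ is an even
unimodular lattice of dimension $144$ and minimum $12$.
\end{theorem}

\begin{proof}
The rule $x(a):=\frac12\sum a_ix_i$ identifies $T(P)$ with
$\Hom_\I(\Lambda,P)$. For any three pairwise $h$-orthogonal roots
$r_1,r_2,r_3$ we have $2Q(x)=\sum Q(x(r_i))$, since the trace of a
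Hermitian form does not depend on the orthonormal basis. In particular
$2.J_2$ acts on $T(P)$ by isometries. By (F2) every root belongs to
such a triple.

Suppose that $x\ne0$ and $Q(x)\le5$. If $x(r)=0$ for some root $r$, we
may assume $x_1=0$. Then $x_2,x_3\in\bar\pi P$ and $x_2+x_3\in2P$,
which gives $Q(x)\ge6$. So $Q(x(r))\ge3$ for all roots. Hence
$Q(x)=5$, and $g(r):=Q(x(r))-\frac{10}3$ takes only the values
$-\frac13$ and $\frac23$ on roots.

On the product of spheres in Lemma \ref{design} we have $g=g_1+g_2$,
where $g_j$ is a quaternionic Hermitian form of trace zero on $U_j$.
So $g$ has mean $0$ on the roots. Consequently $g^2$ has mean $\frac29$
and $g^3$ has mean $\frac2{27}$.

In an orthonormal eigenbasis $g_j=\sum_{k=1}^3a_{jk}w_k$ with
$\sum_ka_{jk}=0$. Here the $w_k$ are the squared lengths of the three
quaternionic coordinates, normalised to have sum 1. On the sphere
$(w_1,w_2,w_3)$ has the Dirichlet distribution with parameters
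$(2,2,2)$. So $g_j^2$ has mean $\frac1{21}\sum_ka_{jk}^2$, and $g_j^3$
has mean $\frac1{84}\sum_ka_{jk}^3$. Lemma \ref{design} now gives
$$\sum_{j,k}a_{jk}^2=\frac{14}3,\qquad\sum_{j,k}a_{jk}^3=\frac{56}9 .$$
But three real numbers with sum zero satisfy
$\sum a_k^3\le(\sum a_k^2)^{3/2}/\sqrt6$. So the second sum is at most
$(14/3)^{3/2}/\sqrt6=14\sqrt7/9<56/9$, a contradiction. Finally
$(2v,0,0)$ has norm 12 for a minimal vector $v$ of $P$.
\end{proof}

\end{document}
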